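\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\per}{per}
\def\cM{{\mathcal M}}
\def\cC{{\mathcal C}}
\def\cW{{\mathcal W}}
\def\HH{{\mathbb H}}
\def\pt{{\mathrm{pt}}}

\begin{document}

\title{Short curves and the homology of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost all of the rational homology of the moduli space of closed hyperbolic surfaces of large genus $g$ is carried by surfaces with systole at least $c\log g$ and Cheeger constant at least $c$, for an absolute $c>0$. The order $\log g$ is best possible. Dually, outside a subspace of exponentially small relative dimension, every cycle in the Deligne-Mumford compactification modulo its boundary must pass through such a surface. The proof maps families of surfaces to a complex of {\it weighted graphs}, whose boundary curves are read off as for filtered screens, and counts the cells that are met.
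\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The fatgraph decomposition led Harer-Zagier and Penner \cite{HZ,P} to the orbifold Euler characteristic $\chi(\cM_g)=B_{2g}/4g(g-1)$ of the moduli space $\cM_g$. Harer and Zagier also showed that the ordinary Euler characteristic is asymptotic to this number, so the total Betti number $b_g$ of $\cM_g$ is at least $C^{-g}g^{2g}$. The computation does not say where the corresponding cycles lie. LaFountain and Penner \cite{LP}, continuing work of McShane-Penner \cite{McP}, described the short curves of a degenerating surface by nested subgraphs called filtered screens, and asked how such a description might yield non-trivial cycles in the Deligne-Mumford compactification $\bar\cM_g$.

Short curves have long been used to study the topology of $\cM_g$. Thurston \cite{Th} observed that shortest curves which do not fill the surface can be lengthened simultaneously. Akrout \cite{A}, following Schmutz Schaller, proved that the systole is a topological Morse function, and Chen \cite{Ch} has applied a smoothing of it to the low-degree homology of $\bar\cM_g$. At the other extreme, Fortier Bourque and Rafi \cite{FR} found superexponentially many local maxima, at heights of order at most $\log\log g$. Surfaces with systole of order $\log g$ exist in every genus by Buser-Sarnak \cite{BS}; see Cai \cite{Cai} for a recent improvement. Their share of the Weil-Petersson volume tends to zero \cite{MiP}, and as far as we know there was no reason to expect them to carry much homology.

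We prove that they carry nearly all of it. Let $\cM_g(L,h)$ be the locus of surfaces with systole greater than $L$ and Cheeger constant greater than $h$. Our main Theorem \ref{thm:main} gives absolute constants $c,C>0$, and for each $\kappa>0$ a number $h>0$, such that
\[
\dim\operatorname{coker}\bigl(H_*(\cM_g(L,h);\mathbb Q)\to H_*(\cM_g;\mathbb Q)\bigr)
\le \bigl(C^g g^{-cg/L}+e^{-\kappa g}\bigr)|\chi(\cM_g)|
\]
for all $g\ge2$ and $L\ge1$. Taking $L$ to be a small multiple of $\log g$, we obtain a basis of the homology in which all but a fraction $e^{-g}$ of the elements are represented by families of expanders with logarithmic systole. The dual statement bears on the question of \cite{LP}: cycles that avoid these surfaces span at most the fraction $e^{-g}$ of the homology of $\bar\cM_g$ modulo its boundary. The order $\log g$ cannot be improved, and some classes must be excepted (Remark \ref{rem:sharp}). We do not determine the best multiple of $\log g$, and our cycles are not explicit.

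The proof turns Thurston's observation into a count. Homology can be lost only at surfaces that are nearly filled by their short curves or by their bottlenecks. We show that such surfaces have few triangulations, refining the bound $(Cg)^{2g}$ of Kahn-Markovi\'c \cite{KM}, which was used in \cite{FKM} to cover the thick part of $\cM_g$. The main difficulty is to pass from a count of surfaces to a bound on homology while losing only a factor $C^g$. This is the purpose of Theorem \ref{thm:graphs}, which draws graphs with $O(g)$ short edges coherently on all the surfaces of a family of dimension $6g-6$.

Section \ref{sec:background} collects facts about the thick part and about isoperimetry. Section \ref{sec:graphs} constructs the graphs, and Section \ref{sec:count}, which is independent of it, counts triangulations. Section \ref{sec:homology} introduces the complex of weighted graphs and proves the main theorem, together with its version for punctured surfaces.

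\section{Background and notation}
\label{sec:background}

Let $F$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $T$, mapping class group $\Gamma$ and moduli space $\cM=\cM_g=T/\Gamma$. We fix
\[
D=6g-6,\qquad r=1/100 .
\]
Homology has rational coefficients and is summed over all degrees. The letters $c,C$ denote positive constants, independent of $g$, which may change from line to line. For a subset $A$ of a hyperbolic surface $X$, we write $|A|$ for its area, $\per(A)$ for its perimeter and $N_t(A)$ for its $t$-neighborhood. We use \cite{B2} for hyperbolic geometry and \cite{Ma} for sets of finite perimeter.

\subsection{The thick part and the curve complex}

Superscripts record conditions on the systole, as in $T^{\ge1}$ and $\cM^{=1}$. The pair $(\cM^{\ge1},\cM^{=1})$ is compact by Mumford's criterion, and it can be triangulated because it is subanalytic.

\begin{definition}[Short geodesic]
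A closed geodesic on $X$ is {\em short} if its length is less than $\frac65\sys(X)$.
\end{definition}

Two distinct lifts of a short geodesic $\gamma$ at distance $d$ in $\HH^2$ give an essential loop of length at most $d+\ell_\gamma/2$. Hence
\begin{equation}
\label{eq:lifts}
d\ge\tfrac25\sys(X).
\end{equation}

If $\sys(X)=1$, the short geodesics have disjoint collars of width greater than $1$, and so span a simplex of the curve complex $\cC$. Barycentric coordinates proportional to $\frac65-\ell_\gamma$ define an equivariant map $\nu:T^{=1}\to\cC$.

We write $H^\Gamma_*$ for the homology of the Borel construction, and $H_*^\Gamma(\pt,\cC)$ for the relative homology of $E\Gamma\times_\Gamma\cC\to B\Gamma$. For a pair $(A,B)$ of $\Gamma$-spaces, an equivariant map $B\to\cC$ induces a map $H_*^\Gamma(A,B)\to H_*^\Gamma(\pt,\cC)$. This depends only on the equivariant homotopy class and is natural in the pair. The next lemma restates Harvey's description \cite{Ha} of the boundary of the thick part.

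\begin{lemma}
\label{lem:duality}
Let $Z\subset\cM^{\ge1}$ be a compact subpolyhedron containing $\cM^{=1}$, with preimage $\tilde Z\subset T$. The dimension of the cokernel of $H_*(\cM^{\ge1}-Z)\to H_*(\cM)$ equals the rank of
\[
\nu_*:H_*^\Gamma(\tilde Z,T^{=1})\to H_*^\Gamma(\pt,\cC).
\]
\end{lemma}

\begin{proof}
Primitive geodesics of length at most $1.7$ are simple and disjoint. Fenchel-Nielsen coordinates and a partition of unity therefore give an invariant vector field $\xi$ on $T$ with $d\ell_\gamma(\xi)=\ell_\gamma$ whenever $\ell_\gamma\le3/2$. Its flow identifies $T^{<3/2}$ equivariantly with $T^{=1}\times(0,3/2)$, the second coordinate being the systole. Thus $T^{\ge1}$ is contractible and $\cM^{>1}\to\cM$ is a homotopy equivalence. Moreover $T^{=1}$ is a deformation retract of $T^{<6/5}$, which is covered by the sets $\{\ell_\gamma<6/5\}$ for simple $\gamma$. Their non-empty intersections are cells and their nerve is $\cC$, so $\nu$ is a homotopy equivalence.

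As $\Gamma$ acts properly on $T$, the rank in question is that of $H_*(Z,\cM^{=1})\to H_*(\cM^{\ge1},\cM^{=1})$. The dual of this map is the second arrow in the exact sequence
\[
H_c^*(\cM^{\ge1}-Z)\to H^*_c(\cM^{>1})\to H^*_c(Z-\cM^{=1}).
\]
Poincar\'e duality for oriented orbifolds identifies the first arrow with $H_*(\cM^{\ge1}-Z)\to H_*(\cM^{>1})$.
\end{proof}

\subsection{Isoperimetry and cuts}

A finite graph $G\subset F$ is {\em essential} if it contains a loop that is not null-homotopic in $F$. It {\em fills} if every loop in $F-G$ is null-homotopic in $F$.

\begin{lemma}
\label{lem:fill}
If $G$ fills the hyperbolic surface $X$, then $|N_1(G)|\ge|X|/2$.
\end{lemma}

\begin{proof}
Each component of $X-G$ lifts to a bounded domain in $\HH^2$, where area is at most perimeter. The coarea formula gives $\int\phi\le\int|\nabla\phi|$ for $\phi=\min(1,d(\cdot,G))$, whence $|X-N_1(G)|\le|N_1(G)|$.
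\end{proof}

The Cheeger constant $h(X)=\inf\per(A)/\min(|A|,|X-A|)$ is continuous on $\cM$. The infimum is attained by a region with smooth boundary \cite{AM,B1}. We need properties of such a region that survive small changes of metric.

\begin{definition}[$h$-cut]
A region $A\subset X$ with smooth boundary is an {\em $h$-cut} if:
\begin{itemize}
\item[i.] $\per(A)\le\per(A')+h|A\triangle A'|+h$ for every set $A'$ of finite perimeter;
\item[ii.] for every $z\in\partial A$, both $A$ and $X-A$ meet the ball $B(z,r)$ in area at least $r^2/20$.
\end{itemize}
\end{definition}

\noindent The complement of an $h$-cut is again an $h$-cut.

\begin{lemma}
\label{lem:cut}
Suppose that $\sys(X)\ge1$ and $h(X)<h<1$, and let $A$ attain $h(X)$. Then $\partial A$ has an essential component, and $A$ is an $h$-cut for every metric sufficiently close to that of $X$.
\end{lemma}

\begin{proof}
If all components of $\partial A$ bounded disks, then $A$ or $X-A$ would lie in a disjoint union of disks and have area at most $\per(A)$. This contradicts $h(X)<1$.

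For every $A'$ we have
\[
\per(A')\ge h(X)\min(|A'|,|X-A'|)\ge\per(A)-h(X)|A\triangle A'|.
\]
For $z\in\partial A$ and $t\le r$, put $v(t)=|A\cap B(z,t)|$ and take $A'=A-B(z,t)$. For almost every $t$ this gives $\sqrt{4\pi v}\le\per(A\cap B(z,t))\le2v'+v$. Hence $v'\ge\sqrt v$ and $v(r/2)\ge r^2/16$. The same holds for $X-A$. These inequalities imply (i) and (ii) after any change of metric with bi-Lipschitz constant sufficiently near $1$.
\end{proof}

\section{Graphs in families}
\label{sec:graphs}

A family of dimension $D$ is covered, with multiplicity $D+1$, by open sets over which there are nets with $O(g)$ points. Superposing these nets uses $O(g^2)$ points, which is too many for our purpose. We shall thin them out by Morse theory on a cube of weights. This is a parametrized form of the rounding arguments that go back to Carath\'eodory's theorem.

\subsection{The energy of a weighted net}

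Fix a smooth function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$.

\begin{definition}[Energy]
Let $\sys(X)\ge1$ and let $P\subset X$ be finite. For $w\in[0,1]^P$ put
\[
u(z)=\sum_{p\in P}w_p\,\psi(d(z,p)),\qquad
\Phi(w)=\int_Xu^{-8}+\sum_{p\in P}w_p(2-w_p).
\]
\end{definition}

Since $u$ is Lipschitz, $\Phi(w)$ is finite exactly when $u>0$ everywhere. The function $\Phi$ is smooth where finite. By Fatou's lemma it is continuous as a map to $[0,\infty]$, also when $X$ and $P$ vary.

\begin{lemma}[Index Lemma]
\label{lem:index}
For every $B>0$ there is $K$, depending only on $B$, with the following property. If $\Phi(w)\le Bg$, then the Hessian of $\Phi$ at $w$ has more than $D$ negative eigenvalues on every coordinate subspace of dimension greater than $Kg$.
\end{lemma}

\begin{proof}
Let $\{z_i\}$ be a maximal $r$-separated subset of $X$, and put
\[
a_i=1+\int_{B(z_i,4r)}u^{-8}+\sum_{p\in B(z_i,4r)}w_p .
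\]
The balls have bounded overlap, so $\sum a_i\le C(1+B)g$. On $B(z_i,3r)$ we have $u\le a_i$ and $|\nabla u|\le Ca_i$. Thus, for $z\in B(z_i,2r)$, we have $u\le2u(z)$ on the ball of radius $cu(z)/a_i$ about $z$. Integrating over this ball gives $a_i\ge cu(z)^{-6}a_i^{-2}$, that is, $u(z)^{-2}\le Ca_i$. Consequently
\begin{equation}
\label{eq:ten}
\int_{B(z_i,2r)}u^{-10}\le Ca_i^2 .
\end{equation}

For a small absolute constant $\theta$, cut $B(z_i,r)$ into at most $C\theta^{-2}a_i$ pieces of diameter at most $\theta a_i^{-1/2}$. Any four points of $P$ in one piece are affinely dependent in normal coordinates at $z_i$. Let $v\in\mathbb R^P$ be a unit vector of coefficients of such a dependence. By Taylor's formula,
\[
u_v(z)=\sum_p v_p\,\psi(d(z,p))
\]
satisfies $|u_v|\le C\theta^2/a_i$, and it is supported in $B(z_i,2r)$. The Hessian of the first term of $\Phi$ is positive semidefinite. By \eqref{eq:ten}, its value on $v$ is $72\int u^{-10}u_v^2\le C\theta^4$, which is at most $1/2$ for small $\theta$.

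There are at most $C\theta^{-2}(1+B)g$ pieces. If $K$ is large, any set of more than $Kg$ points of $P$ therefore contains $2D+2$ disjoint quadruples, each within a piece. The corresponding vectors are orthonormal. On their span the Hessian of the first term has trace at most $D+1$, so at least $D+1$ of its eigenvalues are at most $1$. The Hessian of the second term is $-2$ times the identity.
\end{proof}

Call $w$ {\em sparse} if at most $Kg$ of its coordinates lie strictly between $0$ and $1$.

\begin{lemma}
\label{lem:compress}
Let $E\le Bg$ and $j\le D$. A map $f$ from a $j$-ball to $\{\Phi<E\}$ with sparse boundary values is homotopic within $\{\Phi<E\}$, relative to the boundary, to a map all of whose values are sparse.
\end{lemma}

\begin{proof}
It is enough to find a homotopy during which the boundary values remain sparse. Let $\sigma$ be an open face of the cube, of largest dimension among those met by $f$, and suppose that $\dim\sigma>Kg$. We push $f$ off $\sigma$ while increasing $\max\Phi\circ f$ by an arbitrarily small amount.

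On $\sigma\cap\{\Phi<\infty\}$, let $\Phi'$ be obtained from $\Phi$ by adding $\eta\sum\sqrt{w_p(1-w_p)}$, summed over the free coordinates with $\eta>0$ small, and then a small linear function that makes the result Morse. The added terms are concave, so all critical points in $\{\Phi\le E\}$ have index greater than $D$. Let $\sigma_\delta\subset\sigma$ be the cube on which all free coordinates lie in $[\delta,1-\delta]$. The derivatives of $\Phi$ are bounded on the compact set $\{\Phi\le E\}$. Hence, for small $\delta$, the field $-\nabla\Phi'$ points strictly outward along every facet of $\sigma_\delta$ within this set.

The stable manifolds of $-\nabla\Phi'$ in this set have codimension greater than $j$. After a small perturbation supported in the open set $f^{-1}(\sigma)$, the map $f$ misses them in $\sigma_\delta$. Every point of the image in $\sigma_\delta$ now flows to $\partial\sigma_\delta$, in a finite time that depends continuously on the point, and it stays in $\{\Phi<E\}$ because $\Phi'-\Phi$ is small. This moves $f$ off the interior of $\sigma_\delta$.

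Finally, apply in each coordinate the map $[0,1]\to[0,1]$ that collapses $[0,\delta]$ and $[1-\delta,1]$ and is linear between them. It is close to the identity, and the linear homotopy to the identity preserves every closed face. The new map misses $\sigma$ and meets no new open face of the same or larger dimension. Finitely many such steps finish the proof.
\end{proof}

\subsection{Weighted nets in families}

For the rest of this section, $(X_x)_{x\in Z}$ is a continuous family of hyperbolic surfaces of genus $g$ and systole at least $1$, over a compact polyhedron $Z$ of dimension at most $D$.

\begin{definition}[Net, site, general position]
A {\em net} over $U\subset Z$ is a set of at most $Cg$ continuous sections over $U$, called {\em sites}, such that each point of each fiber is at distance less than $r/2$ from a site. Points of a surface are in {\em general position} if they are distinct and no three lie on a geodesic segment of length at most $2r$.
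\end{definition}

\begin{lemma}
\label{lem:sites}
There are nets over the members of a finite open cover of $Z$ such that, at every $x$, the sites defined at $x$ are in general position.
\end{lemma}

\begin{proof}
Starting from $Z_D=Z$, we construct by descending induction subpolyhedra $Z_j$ of dimension at most $j$, and finitely many nets of {\em stage} $j$ defined over compact sets. We require that any collection of nets of distinct stages be in general position wherever all are defined.

Given $Z_j$, choose a generic net in the fiber over each $x\in Z_j$. The requirements are open and the earlier domains are closed, so this net extends over a compact neighborhood of $x$ in $Z$. Triangulate $Z_j$ so finely that each closed $j$-simplex lies in the interior of one such neighborhood, and give that simplex a copy of the net. Let $Z_{j-1}$ be the $(j-1)$-skeleton. At the end, restrict the nets of each stage $j$ to pairwise disjoint open neighborhoods of the open $j$-simplices of $Z_j$.
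\end{proof}

\begin{proposition}
\label{prop:weights}
For these sites there are continuous weights $t_p:Z\to[0,1]$, each supported in the domain of $p$, such that for every $x$ at most $Cg$ weights are non-zero and every point of $X_x$ is at distance less than $r$ from a site of weight $1$.
\end{proposition}

\begin{proof}
Take a partition of unity subordinate to the cover, and let $w_p^0$ be the function belonging to the net of $p$. Then $u\ge1$, so $\Phi_x(w^0(x))\le C_0g$ with $C_0$ absolute. Put $B=C_0+2$.

Triangulate $Z$. For a closed simplex $s$, let $P_s$ be the set of sites $p$ such that $s$ meets the support of $w^0_p$. If $s'$ is a face of $s$, then $[0,1]^{P_{s'}}$ is a face of $[0,1]^{P_s}$. By compactness, the triangulation can be chosen so fine that all sites of $P_s$ are defined on $s$, and that $\min(\Phi_x(w),Bg)$ varies by less than a prescribed $\epsilon$ as $x$ ranges over $s$, for each fixed $w\in[0,1]^{P_s}$.

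We make $w^0$ sparse on successive skeleta, always keeping $s$ mapped into $[0,1]^{P_s}$. If the map is sparse on $\partial s$, apply Lemma \ref{lem:compress} with the energy at the barycenter of $s$. Extend the homotopy to each larger simplex $s''$ by retracting $s''\times[0,1]$ onto $s''\times\{0\}\cup\partial s''\times[0,1]$. There are at most $(D+1)^2$ rounds of such operations, and each raises the maximal energy by at most $3\epsilon$. For small $\epsilon$ we obtain a map $w$ that is everywhere sparse and has energy less than $Bg$.

Then at most $(K+B)g$ coordinates of $w(x)$ are non-zero, and $u>0$ everywhere. By compactness there is $\delta>0$ such that every point of every fiber is at distance less than $r$ from a site with $w_p\ge\delta$. Put $t_p=\min(1,w_p/\delta)$.
\end{proof}

\subsection{The convex hull construction}

We now pass from weighted nets to graphs, in the manner of \cite{EP,NP}.

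\begin{theorem}
\label{thm:graphs}
There are embedded graphs $\Delta_x\subset X_x$, for $x\in Z$, with the following properties:
\begin{itemize}
\item[i.] $\Delta_x$ has at most $Cg$ edges, each a geodesic segment of length less than $2r$;
\item[ii.] $\Delta_x$ extends to a continuously varying subgraph of $\Delta_{x'}$, for $x'$ near $x$;
\item[iii.] every smooth closed curve in $X_x$ is homotopic to a closed edge-path of $\Delta_x$ in its $2r$-neighborhood.
\end{itemize}
\end{theorem}

\begin{proof}
Lift the sites of positive weight to the hyperboloid in Minkowski space, and put $\hat p=p/t_p$. For $z\in\HH^2$, let $S(z)$ be the set of lifts minimizing $-z\cdot\hat p=\cosh d(z,p)/t_p$. By Proposition \ref{prop:weights}, $S(z)\subset B(z,r)$. Join $p$ to $q$ whenever $S(z)=\{p,q\}$ for some $z$.

No site lies inside an edge, by general position. If the edges $pq$ and $p'q'$ have a common interior point, then $a\hat p+b\hat q=a'\hat p'+b'\hat q'$ with positive coefficients. There is a linear functional equal to $1$ at $\hat p,\hat q$ and greater than $1$ at all other rescaled lifts. Hence $a+b\ge a'+b'$, with equality only if the edges coincide. By symmetry they do coincide. The quotient $\Delta_x$ is thus embedded. It has no loops or multiple edges since $\sys(X_x)\ge1$, so Euler's formula gives (i).

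If $S(z)=\{p,q\}$, then $y\mapsto y\cdot(\hat p-\hat q)$ changes sign near $z$, and all other sites give strictly larger values there. Both facts persist for $x'$ near $x$, since any new sites have small weight. This proves (ii).

Any three elements of $S(z)$ are linearly independent, by general position, and so determine $z$. Hence $S(z)$ has three or more elements at only finitely many points of $X_x$. Move the given curve by less than $r$ so that it avoids these points and is transverse to the bisectors. The successive minimizing sites along it form the required edge-path.
\end{proof}

\section{Counting triangulations}
\label{sec:count}

All surfaces in this section have systole at least $1$.

\begin{definition}[Fine triangulation, type]
A geodesic triangulation is {\em fine} if its triangles have diameter less than $r$ and its vertices are more than $r/4$ apart. The {\em type} of a cell decomposition of a surface, or of a graph in it, is its class under orientation-preserving homeomorphisms.
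\end{definition}

A Delaunay triangulation of a maximal $r/3$-separated set is fine, as is any small perturbation of it. A fine triangulation has bounded valence and between $2g$ and $Cg$ edges. The same is true of its dual.

\subsection{Systems of cycles}

\begin{definition}[System of cycles, gain]
A {\em system of cycles} in a cell decomposition of $F$ consists of a subgraph $H$, simple cycles $c_1,\dots,c_m$ in $H$ with $m\ge1$, and an edge $e_i$ of each $c_i$ that lies on no other $c_j$. Its {\em length} is the sum of the numbers of edges of the $c_i$. Its {\em gain} is $m-b$, where $b$ is the number of components of $F-H$ that border some $e_i$.
\end{definition}

\noindent A single non-separating cycle is a system of gain $0$.

\begin{lemma}
\label{lem:encode}
Fix a constant $C_0$ and let $0\le k\le g$. There are at most $C^gg^{2g-k}$ types of cell decompositions with valence at most $C_0$ and at most $C_0g$ edges that have a system of length at most $C_0g$ and gain at least $k$.
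\end{lemma}

\begin{proof}
Suppose there are $v$ vertices, $n$ edges and $f$ faces. Call a face {\em inner} if it lies in one of the $b$ components, and {\em outer} otherwise. Choose a rooted dual spanning tree in each of these components, and extend these to a dual spanning forest with $b$ trees. Call an edge {\em hidden} if it is dual to an edge of the forest or is one of the $e_i$. Both sides of each $e_i$ are inner, so no $e_i$ is dual to an edge of the forest, and there are $f-b+m$ hidden edges.

To $e_i$ assign the cycle $c_i$. To the edge separating a face from its parent assign the boundary of that face. Order the hidden edges as follows: first those of the outer faces, children before parents; then the $e_i$; then those of the inner faces, children before parents. The cycle of each hidden edge traverses that edge once, and every other hidden edge on it comes earlier.

Number the $2n$ half-edges so that those at each vertex are consecutive and in cyclic order. Record the following data:
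\begin{itemize}
\item the division of the half-edges into vertices, and the set of hidden half-edges;
\item one half of each hidden edge, and the sequence of turns leading from it around its cycle to the other half;
\item the pairing of the half-edges that are not hidden.
\end{itemize}
These data determine the decomposition: whenever a sequence of turns can be followed through known edges it reveals a hidden edge, and the ordering shows that all are eventually revealed.

The sequences have total length at most $2n+C_0g$, so the first two items have at most $C^g$ possibilities. The third has at most $(2n)^{n-f+b-m}$. On the other hand, a decomposition has at most $2n$ automorphisms, so each type has at least $v!/2n$ different numberings. Since $v\ge 2n/C_0$, this is at least $C^{-g}n^v$. The lemma follows from $n-f-v=2g-2$.
\end{proof}

\subsection{Surfaces crowded by short geodesics}

A filling set of systoles of length $\ell$ has at least $cg/\ell$ members \cite{APP}. We show that this many curves can each be made to save a factor $g$ in the count.

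\begin{proposition}
\label{prop:short}
Let $L\ge1$. Consider the surfaces $X$ with $\sys(X)\le L$ on which the $2$-neighborhood of the union of the short geodesics has area at least $|X|/4$. Their fine triangulations have at most $C^gg^{2g-cg/L}$ types.
\end{proposition}

\begin{proof}
Let $\tau$ be a fine triangulation of such an $X$, and let $\ell=\sys(X)$. We find a system of cycles of large gain in $\tau$ or in its dual $\tau^*$.

Each short geodesic $\gamma$ can be pushed within the triangles to a closed edge-path $\hat\gamma$, monotonically parametrized so that $d(\hat\gamma(t),\gamma(t))<r$. If $\hat\gamma$ visits a vertex twice, then by \eqref{eq:lifts} the two corresponding points bound an arc of $\gamma$ within $r$ of that vertex, and we make $\hat\gamma$ constant on this arc. Thus $\hat\gamma$ may be taken simple. It then has at most $C_1\ell$ edges, with $C_1$ absolute, and its distinct lifts are at least $\ell/3$ apart. We fix one such $\hat\gamma$ for each $\gamma$.

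Let $R$ be a large absolute constant, let $\theta$ be small in terms of $R$, and put $m=\lfloor\theta g/\ell\rfloor$. We may assume $m\ge1$, as otherwise gain $0$ suffices. Choose points $y_1,\dots,y_m$ independently and uniformly in the $2$-neighborhood of the short geodesics. Let $z_i$ be a nearest point to $y_i$ on a short geodesic $\gamma_i$, chosen as a measurable function of $y_i$, and put
\[
H=\bigcup_j\hat\gamma_j,\qquad H_i=\bigcup_{j\ne i}\hat\gamma_j .
\]

For a component $A$ of the preimage $\tilde H_i\subset\HH^2$, let $\pi_A$ be its stabilizer in $\pi_1(X)$, and let $K(A)$ be the convex hull of the limit set of $\pi_A$. Since $A$ is a union of lifts of the $\hat\gamma_j$, it lies in $N_r(K(A))$. Call $i$ {\em isolated} if the lifts of $z_i$ are at distance greater than $R+1$ from all these sets $K(A)$.

Suppose the graph $A/\pi_A$ has $n'$ edges. It carries the fundamental group of $\HH^2/\pi_A$, so the core $K(A)/\pi_A$ has area at most $2\pi n'$. Each end of $\HH^2/\pi_A$ lies in its own annular component of the complement of this graph, so the core has boundary length at most $2rn'$; here a core that is a closed geodesic is counted twice. It follows that the $(R+3)$-neighborhoods of the $K(A)$ project to a set of area at most $Ce^Rm\ell\le Ce^R\theta g$. This set is independent of $y_i$. For small $\theta$, each index is therefore isolated with probability at least $9/10$. We fix a choice with at least $9m/10$ isolated indices.

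For isolated $i$, write $z_i=\gamma_i(0)$, and let $e_i$ be an edge of $\hat\gamma_i$ containing $\hat\gamma_i(0)$. It does not lie in $H_i$.

\smallskip
\noindent{\bf Claim.} If a component $U$ of $X-H$ bordering $e_i$ is a disk, then its boundary path has at least $20C_1\ell$ edges.
\smallskip

\noindent{\bf Proof.} Choose compatible lifts $\tilde z$, $\tilde e$, $\Lambda$, $\tilde U$ of $z_i$, $e_i$, $\hat\gamma_i$, $U$. The line $\Lambda$ separates the plane, so the boundary of $\tilde U$ traverses $\tilde e$ exactly once. The rest of this boundary contains a path $\beta$ joining the two halves of $\Lambda-\tilde e$ and meeting $\Lambda$ only at its endpoints $p,q$. Each edge of $\beta$ lies in $\tilde H_i$ or in another lift of $\hat\gamma_i$, and its first and last edges lie in $\tilde H_i$.

Thus $p$ and $q$ are farther than $R$ from $\tilde z$. They lie within $r$ of opposite geodesic rays from $\tilde z$, so they subtend an angle of at least $\pi/2$ there. Also $\hat\gamma_i$ meets $H_i$, which forces $3\ell/5>R$. By \eqref{eq:lifts}, every other lift of $\hat\gamma_i$ therefore lies in a convex set at distance at least $R/2$ from $\tilde z$. So does every component of $\tilde H_i$. Each such set subtends an angle of at most $4e^{-R/2}$.

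Suppose $\beta$ meets $k$ other lifts of $\hat\gamma_i$. By skipping ahead to its last visit to each lift that it reaches, we connect $p$ to $q$ by a chain of at most $k$ lifts and $k+1$ components of $\tilde H_i$. Hence $4(2k+1)e^{-R/2}\ge\pi/2$, and $k\ge20C_1$ if $R$ is large. The lifts are $\ell/3$ apart, so $\beta$ has length at least $k\ell/3$ and has at least $k\ell$ edges. This proves the claim.
\smallskip

The boundary paths of $X-H$ have at most $2C_1m\ell$ edges in all, so at most $m/10$ disks border the $e_i$. If at most $m/2$ components of $X-H$ are not disks, then $H$ and the isolated $\hat\gamma_i$ form a system of gain at least $3m/10$ and length at most $C_1g$.

Suppose instead that more than $m/2$ components are not disks. Every component of $H$ is essential, so each of these regions contains an essential loop, and hence an essential simple cycle of $\tau^*$. Choose one in each. If two of them bound an annulus, that annulus contains some $\hat\gamma_j$ isotopic to them. Distinct $\hat\gamma_j$ are not isotopic, so no three of the chosen cycles are. We thus obtain $s>m/4$ disjoint, essential and pairwise non-isotopic cycles in $\tau^*$.

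Form the graph with a vertex for each complementary piece of these cycles and an edge for each cycle. If its first Betti number is at least $s/10$, then the cycles outside a spanning tree are at least $s/10$ disjoint cycles with connected complement.

Otherwise there are $v>9s/10$ pieces. Planar pieces have valence at least three, so at least $3v/2-s>7s/20$ pieces have positive genus. Delete an endpoint of each edge outside a spanning tree, and color the remaining forest with two colors. This gives more than $s/8$ pieces of positive genus whose closures are disjoint embedded subcomplexes of $\tau^*$. Each contains a simple cycle having odd intersection number with a loop in the same piece. These cycles are disjoint and independent in $H_1(F;\mathbb Z/2)$, so again their complement is connected.

In both cases $\tau^*$ has a system of gain at least $m/40-1$, whose length is at most the number of edges. Apply Lemma \ref{lem:encode} to $\tau$ and $\tau^*$.
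\end{proof}

\subsection{Surfaces crowded by cuts}

\begin{proposition}
\label{prop:cuts}
For every $\kappa>0$ there is $h\in(0,1)$, independent of $g$, with the following property. Consider the surfaces $X$ having $h$-cuts $A_1,\dots,A_k$, with $k\le D+1$, such that $|N_2(\bigcup\partial A_j)|\ge|X|/4$. Their fine triangulations have at most $e^{-\kappa g}g^{2g}$ types.
\end{proposition}

\begin{proof}
We shall choose a small absolute constant $\eta$, then $\epsilon$ in terms of $\kappa$, and then $h$. The constants $C$ and the implied constants below are independent of all three.

Call an intersection of sets $A_j$ or $X-A_j$, with distinct indices, a {\em box}, and call it an {\em atom} if all indices occur. For an $h$-cut $A$ and a set $Q$ of finite perimeter, submodularity of perimeter gives
\[
\per(Q\cap A)\le\per(Q)+\per(A)-\per(Q\cup A)\le\per(Q)+h|Q-A|+h .
\]
By induction, every box has perimeter at most $h|X|+hk\le2h|X|$.

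Start with the trivial partition of $X$. Suppose a piece $Y$ has $|Y|>\epsilon|X|$ and no atom contains the fraction $1-\eta$ of its area. Intersect $Y$ successively with whichever of $A_j$ and $X-A_j$ retains more area, and stop when less than the fraction $1-\eta$ is left. The resulting box splits $Y$ into two parts, each of area at least $\eta|Y|$. Repeat as long as possible. Each split raises the total perimeter by at most $4h|X|$. We end with a partition $\{Y_a\}$ satisfying
\[
|Y_a|\ge\eta\epsilon|X|,\qquad \sum_a\per(Y_a)\le h'|X|,\qquad\text{where } h'=\frac{4h}{\eta\epsilon} .
\]
Call $Y_a$ {\em small} if $|Y_a|\le\epsilon|X|$.

\smallskip
\noindent{\bf Claim.} The small pieces have total area at least $\eta|X|$.
\smallskip

\noindent{\bf Proof.} Otherwise at most $1/\epsilon$ atoms $Q$ cover all but $2\eta|X|$ of the area. If $B$ is an $r$-ball centered on some $\partial A_j$, then each atom misses an area $r^2/20$ of $B$. The relative isoperimetric inequality gives $|Q\cap B|\le C\per(Q;B)$, so
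\[
|B|\le\Bigl|B-\bigcup Q\Bigr|+C\sum_Q\per(Q;B).
\]
Summing over a maximal disjoint family of such balls, we find that $|N_2(\bigcup\partial A_j)|\le C(\eta+h/\epsilon)|X|$. For small $\eta$ and $h$ this contradicts the hypothesis, and the claim follows.
\smallskip

Let $\tau$ be a fine triangulation. Give each vertex $z$ a color $a(z)$ maximizing $|Y_a\cap B(z,r)|$. Every other piece occupies at most half of this ball, so the relative isoperimetric inequality yields
\[
\sum_z|B(z,r)-Y_{a(z)}|=O(h'g).
\]
The balls about adjacent vertices overlap in a definite area. Hence only $O(h'g)$ edges have endpoints of different colors. Each triangle lies in the balls about its vertices, so the triangles wholly of color $a$ have total area $|Y_a|+O(h'g)$.

Let $v_a,e_a,f_a$ count the vertices, edges and triangles wholly of color $a$. Choose a dual spanning tree, and suppose it crosses $t_a$ of these edges. Then $t_a\le f_a+O(h'g)$ and $2e_a=3f_a+O(h'g)$. Summing angle defects gives $\pi f_a-2\pi v_a=|Y_a|+O(h'g)$. For small $h$ we conclude that
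\[
x_a:=e_a-t_a-v_a\ge\frac{|Y_a|}{2\pi}-O(h'g)\ge\frac{|Y_a|}{10}.
\]

Now encode $\tau$ as in Lemma \ref{lem:encode}, hiding only the edges crossed by the tree, and numbering the half-edges color by color. Record also the division into colors and the set of half-edges whose partner has another color. This costs a factor $C^g$. Suppose $n_a$ of the $2n$ half-edges are at vertices of color $a$. An edge of color $a$ that is not hidden now costs a factor $n_a$ instead of $2n$, while the number of numberings is at least $\prod v_a!/2n\ge C^{-g}\prod n_a^{v_a}$. The number of types is therefore at most
\[
C^g(2n)^{2g-1}\prod_a(n_a/2n)^{x_a},
\]
maximized over the numerical data that occur. All the $x_a$ are positive. For a small piece, $n_a/2n\le C(\epsilon+h')\le C\epsilon$. By the claim, the $x_a$ of the small pieces sum to at least $\eta g/2$. The bound is thus at most $C^g(C\epsilon)^{\eta g/2}g^{2g}$, and we choose $\epsilon$ accordingly.
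\end{proof}

\section{Weighted graphs and homology}
\label{sec:homology}

\subsection{The space of weighted graphs}

\begin{definition}[Weighted graph]
A {\em weighted graph} is a finite graph $G\subset F$ without isolated vertices, with a weight in $(0,1]$ on each edge, such that the edges of weight $1$ form an essential subgraph. We write $G^{\ge t}$ for the union of the edges of weight at least $t$, and $\cW$ for the set of isotopy classes of weighted graphs.
\end{definition}

Fixing $G$ and $G^{\ge1}$ and varying the other weights gives an open cube, taken modulo a finite group of permutations of its coordinates. We attach its faces by allowing the weights $0$ and $1$ and deleting edges of weight $0$. Subdivision according to the order of the weights makes $\cW$ a $\Gamma$-CW complex. The graphs that do not fill form an invariant subcomplex $\cW_\infty$.

A mapping class that fixes every oriented edge of a filling graph is trivial, so cubes outside $\cW_\infty$ have finite stabilizers. Filtering by the dimension of the cubes, we obtain for every invariant union of closed cubes $\cW'\supset\cW_\infty$ the bound
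\begin{equation}
\label{eq:cubes}
\dim H_*^\Gamma(\cW',\cW_\infty)\le\#\{\text{orbits of open cubes in }\cW'-\cW_\infty\}.
\end{equation}

The following is modeled on the boundary of a filtered screen \cite{LP}.

\begin{definition}[Boundary of a weighted graph]
If $G$ is essential and does not fill, then a regular neighborhood of $G$ has at least one essential boundary curve. Let $\partial G\in\cC$ be the barycenter of the simplex spanned by these curves. For a weighted graph in $\cW_\infty$, put
\[
\mu(G)=\int_0^1\partial(G^{\ge t})\,dt .
\]
\end{definition}

Nested graphs have nested regular neighborhoods, so all curves in the integral can be taken disjoint. The result is a point of $\cC$ depending piecewise linearly on the weights. Thus $\mu:\cW_\infty\to\cC$ is a continuous equivariant map.

\begin{lemma}
\label{lem:overlay}
Fix a type of fine triangulation. The subgraphs of the graphs $\Delta_x$ of Theorem \ref{thm:graphs} that are transverse to a fine triangulation of that type have at most $C^g$ types.
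\end{lemma}

\begin{proof}
Each of the $O(g)$ edges crosses boundedly many edges of the triangulation. Cutting along the triangulation therefore gives a plane graph in each triangle, which we take to include the sides of the triangle, and these graphs have $O(g)$ edges in all. They determine the type. By Tutte \cite{Tu} there are at most $C^k$ rooted plane maps with $k$ edges. Such a bound also holds for disconnected graphs, since these can be connected by adding marked edges. Finally, there are at most $C^g$ ways to distribute the number of edges among the triangles.
\end{proof}

\subsection{The homology of moduli space}

Recall that $\cM_g(L,h)$ is the set of $X\in\cM_g$ with $\sys(X)>L$ and $h(X)>h$. We can now prove the main result.

\begin{theorem}
\label{thm:main}
There are absolute constants $c,C>0$, and for every $\kappa>0$ there is $h>0$, such that for all $g\ge2$ and $L\ge1$ the cokernel of
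\[
H_*(\cM_g(L,h);\mathbb Q)\to H_*(\cM_g;\mathbb Q)
\]
has dimension at most $\bigl(C^gg^{-cg/L}+e^{-\kappa g}\bigr)\,|\chi(\cM_g)|$.
\end{theorem}

\begin{proof}
Let $\kappa'$ exceed $\kappa$ by a large absolute constant, and let $2h$ be the number that Proposition \ref{prop:cuts} provides for $\kappa'$. Let $\Gamma'\subset\Gamma$ be a torsion-free normal subgroup of finite index. From a sufficiently fine equivariant triangulation of $(T^{\ge1},T^{=1})$, choose an invariant subcomplex $\tilde Z$ such that, within $T^{\ge1}$,
\[
\{\sys\le L\}\cup\{h(X)\le h\}\ \subset\ \tilde Z\ \subset\ \{\sys<L+1\}\cup\{h(X)<2h\}.
\]
By Lemma \ref{lem:duality}, it suffices to bound the rank of $\nu_*$ on $H_*^\Gamma(\tilde Z,T^{=1})$. The compact polyhedron $Z'=\tilde Z/\Gamma'$ carries a family of surfaces, and Theorem \ref{thm:graphs} gives graphs $\Delta_x$ on them.

For each $x_0\in Z'$ we choose a neighborhood $V$ and a continuously varying essential curve $\alpha(x)\subset X_x$, for $x\in V$, in one of two ways:
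\begin{itemize}
\item[1.] If $\sys(X_{x_0})<L+1$, then $\alpha$ is the geodesic in the class of a systole of $X_{x_0}$. We take $V$ so small that $\alpha$ remains short and $\sys<L+1$.
\item[2.] Otherwise $h(X_{x_0})<2h$. By Lemma \ref{lem:cut}, we may take $\alpha$ to be an essential boundary component of a $2h$-cut throughout $V$. We take $V$ so small that $\sys>1$.
\end{itemize}
By Theorem \ref{thm:graphs}, after shrinking $V$ there is a continuously varying essential subgraph of $\Delta_x$ in $N_{3r}(\alpha(x))$.

Pass to a finite refinement $\{V_i\}$ of multiplicity at most $D+1$, with curves $\alpha_i(x)$ and subgraphs $G_i(x)$. Choose continuous functions $\rho_i:Z'\to[0,1]$, supported in $V_i$, with $\max_i\rho_i=1$ everywhere. Let $G(x)$ be the union of the $G_i(x)$ with $\rho_i(x)>0$, and give an edge $e$ the weight
\[
\max\{\rho_i(x):e\subset G_i(x)\}.
\]
This is a weighted graph, because its edges of weight $1$ include some $G_i(x)$. Near any point, the union of the relevant $G_i(x)$ moves by an isotopy and the weights vary continuously. Using the markings, we thus obtain a continuous $\Gamma'$-equivariant map
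\[
\Psi:\tilde Z\to\cW .
\]

If $\sys(X_x)=1$, only curves of the first kind occur, and $G(x)$ lies in the disjoint collars of the short geodesics. Hence $\Psi(T^{=1})\subset\cW_\infty$. Moreover, both $\mu\Psi$ and $\nu$ send each point of $T^{=1}$ into the simplex spanned by its short geodesics, so they are linearly and equivariantly homotopic.

Let $\cW'$ be the smallest $\Gamma$-invariant union of closed cubes containing $\cW_\infty$ and the image of $\Psi$. We have shown that the composite
\[
H_*^{\Gamma'}(\tilde Z,T^{=1})\to H_*^{\Gamma}(\tilde Z,T^{=1})\xrightarrow{\ \nu_*\ }H_*^\Gamma(\pt,\cC)
\]
equals $\mu_*\Psi_*$, and so factors through $H_*^\Gamma(\cW',\cW_\infty)$. Its first arrow is onto, by transfer. By \eqref{eq:cubes}, the rank of $\nu_*$ is therefore at most the number of orbits of open cubes in $\cW'-\cW_\infty$.

Up to $\Gamma$, each such cube is obtained from a filling graph $G(x)$ by declaring each edge to be deleted, free or of weight $1$. The number of orbits is thus at most $C^g$ times the number of types of filling graphs $G(x)$.

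If $G(x)$ fills, then by Lemma \ref{lem:fill} the $2$-neighborhood of the curves $\alpha_i(x)$ has area at least $|X_x|/2$. The curves of one of the two kinds account for at least $|X_x|/4$, and there are at most $D+1$ of them. So $X_x$ is one of the surfaces in Proposition \ref{prop:short}, with $L+1$ in place of $L$, or one of those in Proposition \ref{prop:cuts}. Choosing a fine triangulation transverse to $G(x)$ and applying Lemma \ref{lem:overlay}, we find
\[
\operatorname{rank}\nu_*\le C^g\bigl(g^{-cg/L}+e^{-\kappa'g}\bigr)g^{2g}.
\]
The Harer-Zagier formula gives $|\chi(\cM_g)|\ge C^{-g}g^{2g}$, and the theorem follows.
\end{proof}

\begin{corollary}
\label{cor:almostall}
For every $\kappa>0$ there is $c>0$ such that the following hold for all large $g$, where $\mathcal E_g=\cM_g(c\log g,c)$ and $b_g=\dim H_*(\cM_g)$:
\begin{itemize}
\item The classes represented by cycles in $\mathcal E_g$ form a subspace of $H_*(\cM_g)$ of dimension at least $(1-e^{-\kappa g})b_g$.
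\item The space $H_*(\bar\cM_g,\bar\cM_g-\cM_g)$, of dimension $b_g$, has a subspace of dimension at most $e^{-\kappa g}b_g$ that contains the class of every relative cycle disjoint from $\mathcal E_g$.
\end{itemize}
\end{corollary}

\begin{proof}
For $L=\epsilon\log g$ we have $g^{-cg/L}=e^{-cg/\epsilon}$. For large $g$ we also have $b_g\ge|\chi(\cM_g)|/2$, by \cite{HZ}. The first assertion follows from the theorem with $\kappa+1$ in place of $\kappa$ and $\epsilon$ small.

For the second, Poincar\'e duality identifies the relative homology with $H^*(\cM_g)$. A cycle disjoint from the open set $\mathcal E_g$ gives a class in the kernel of restriction to $H^*(\mathcal E_g)$, and this kernel is dual to the cokernel just estimated.
\end{proof}

\begin{corollary}
Let $\cM_{g,s}$ be the moduli space with $s\ge1$ labeled punctures, and let $\cM_{g,s}(L,h)$ be the preimage of $\cM_g(L,h)$ under the map filling them in. With the constants of Theorem \ref{thm:main}, the cokernel of $H_*(\cM_{g,s}(L,h))\to H_*(\cM_{g,s})$ has dimension at most
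\[
3(s+1)^2\bigl(C^gg^{-cg/L}+e^{-\kappa g}\bigr)\,|\chi(\cM_{g,s})|,
\]
where $\chi$ again denotes the orbifold Euler characteristic.
\end{corollary}

\begin{proof}
The fiber of $\cM_{g,s}\to\cM_g$ is $F^s-\Sigma$, where $\Sigma$ is the union of the diagonals. Replace the homology of each Borel construction by that of the associated bundle with fiber pair $(F^s,\Sigma)$. The proofs of Lemma \ref{lem:duality} and Theorem \ref{thm:main} apply unchanged, except that each orbit in \eqref{eq:cubes} now contributes at most $\dim H_*(F^s,\Sigma)=\dim H_*(F^s-\Sigma)$. The fibrations forgetting one point at a time bound this by
\[
(2g+2)\prod_{i=1}^{s-1}(2g+i)\le3(s+1)^2\prod_{i=0}^{s-1}(2g-2+i).
\]
The last product is $|\chi(\cM_{g,s})/\chi(\cM_g)|$.
\end{proof}

\begin{remark}
\label{rem:sharp}
An area comparison gives $\sys(X)\le2\log(4g-2)$ for every $X$, so the order $\log g$ in Corollary \ref{cor:almostall} is best possible.

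The exceptional classes cannot be dispensed with either. Packing balls about the $2g+2$ Weierstrass points shows that a hyperelliptic surface has systole less than $6$. The hyperelliptic locus has a non-zero class in $H^{2g-4}(\cM_g)$, detected by pairing with $\lambda_g\lambda_{g-1}$ \cite{FP}. Hence $H_*(\cM_g^{>6})\to H_*(\cM_g)$ is never onto.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} C. Adams and F. Morgan, {\em Isoperimetric curves on hyperbolic surfaces}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{A} H. Akrout, {\em Singularit\'es topologiques des systoles g\'en\'eralis\'ees}, Topology 42 (2003).

\bibitem{APP} J. Anderson, H. Parlier and A. Pettet, {\em Small filling sets of curves on a surface}, Topology Appl. 158 (2011).

\bibitem{B1} P. Buser, {\em A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{B2} P. Buser, {\em Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

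\bibitem{BS} P. Buser and P. Sarnak, {\em On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994).

\bibitem{Cai} Y. Cai, {\em A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem{Ch} C. Chen, {\em Stability phenomena in Deligne-Mumford compactifications via Morse theory}, arXiv:2511.13695.

\bibitem{EP} D. B. A. Epstein and R. C. Penner, {\em Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988).

\bibitem{FP} C. Faber and R. Pandharipande, {\em Logarithmic series and Hodge integrals in the tautological ring}, Michigan Math. J. 48 (2000).

\bibitem{FKM} A. Fletcher, J. Kahn and V. Markovi\'c, {\em The moduli space of Riemann surfaces of large genus}, Geom. Funct. Anal. 23 (2013).

\bibitem{FR} M. Fortier Bourque and K. Rafi, {\em Local maxima of the systole function}, arXiv:1807.08367.

\bibitem{HZ} J. Harer and D. Zagier, {\em The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

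\bibitem{Ha} W. J. Harvey, {\em Boundary structure of the modular group}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, 1981.

\bibitem{KM} J. Kahn and V. Markovi\'c, {\em Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).

\bibitem{LP} D. J. LaFountain and R. C. Penner, {\em Filtered screens and augmented Teichm\"uller space}, arXiv:1112.3915.

\bibitem{Ma} F. Maggi, {\em Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{McP} G. McShane and R. C. Penner, {\em Stable curves and screens on fatgraphs}, preprint, 2007.

\bibitem{MiP} M. Mirzakhani and B. Petri, {\em Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem{NP} M. N\"a\"at\"anen and R. C. Penner, {\em The convex hull construction for compact surfaces and the Dirichlet polygon}, Bull. London Math. Soc. 23 (1991).

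\bibitem{P} R. C. Penner, {\em Perturbative series and the moduli space of Riemann surfaces}, J. Differential Geom. 27 (1988).

\bibitem{Th} W. Thurston, {\em A spine for Teichm\"uller space}, preprint, 1985.

\bibitem{Tu} W. T. Tutte, {\em A census of planar maps}, Canad. J. Math. 15 (1963).

\end{thebibliography}

\end{document}
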